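\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cU{\mathcal U}\def\cP{\mathcal P}\def\cB{\mathcal B}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{An analytic flow with simple Lebesgue spectrum\\ on the three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a real-analytic time change of a minimal linear flow on $\T^3$ that has simple Lebesgue spectrum. This solves the flow version of Banach's problem in the analytic category. We also determine, in every dimension, which linear flows have a mixing smooth or analytic time change: either all their time changes are rigid, or one of them has countable Lebesgue spectrum.
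\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Time changes with Lebesgue spectrum}

On a quasi-minimal component, a multi-valued Hamiltonian flow on a surface has the orbits of a translation flow. Any mixing it displays comes from the speed at which these orbits are traversed. The outcome depends delicately on arithmetic: Fayad, Kanigowski and Zelada \cite{FKZ} showed that even asymmetric saddle loops do not force mixing. Behind this work is a question that goes back to Kolmogorov \cite{Ko1,Ko2}. How chaotic can an analytic conservative flow be if its orbits are straight lines, and which arithmetic conditions decide this?

We study the question for flows without fixed points.

\begin{definition}
Let $\omega\in\R^d$ have rationally independent coordinates and let $F:\T^d\to(0,\infty)$ be smooth with integral $1$. The flow $(\phi_t)$ of the vector field $\omega/F$ is a \emph{time change} of the linear flow $\omega$. It is minimal, and $\mu=F\,dx$ is its only invariant probability. It has \emph{simple} (respectively \emph{countable}) \emph{Lebesgue spectrum} if its Koopman representation on $L^2_0(\mu)$ is equivalent to one copy (respectively countably many copies) of the translation action on $L^2(\R)$.
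\end{definition}

The following results are the closest to ours.

1) On $\T^2$, analytic time changes are conjugate to linear flows if the slope is Diophantine \cite{Ko1} and can be weakly mixing otherwise \cite{Sh}. Katok \cite{Ka} proved that their spectrum is always singular.

2) On $\T^3$, Fayad constructed mixing analytic time changes \cite{Fa1}, using frequency vectors introduced by Yoccoz \cite{Yo}. He later obtained smooth mixing examples of rank one \cite{Fa2} and with singular spectrum \cite{Fa3}. Fayad and Krikorian \cite{FK} proposed studying the spectral type of mixing time changes with simple spectrum.

3) Banach's problem asks for a system with simple Lebesgue spectrum; see \cite{FFK} for its role in the study of surface flows. Prikhod'ko \cite{Pr} constructed a measurable flow with this property. A recent preprint \cite{OAI} constructs a $C^\infty$ diffeomorphism of $\T^3$ with this property.

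To our knowledge, no analytic flow with simple Lebesgue spectrum was known, and no smooth time change of a linear flow was known to have an absolutely continuous spectral component. Our main result is:

\begin{theorem}\label{thm1}
Arbitrarily close to any constant vector field on $\T^3$, there is a real-analytic time change of a minimal linear flow with simple Lebesgue spectrum.
\end{theorem}

The second result identifies the arithmetic condition for mixing. Put
$$\psi_\omega(R)=\min\{|k\cdot\omega|:\ k\in\Z^d,\ 0<|k|\le R\}.$$
We call a flow \emph{rigid} if $\phi_{t_n}\to\mathrm{id}$ uniformly for some $t_n\to\infty$. A rigid flow has singular spectrum and is not mixing.

\begin{theorem}\label{thm2}
Let $d\ge2$ and let $\omega\in\R^d$ be rationally independent.
\begin{enumerate}
\item[(i)] If $-\log\psi_\omega(R)/\log R\to\infty$, some $C^\infty$ time change of $\omega$ has countable Lebesgue spectrum. Otherwise every $C^\infty$ time change of $\omega$ is rigid.
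\item[(ii)] If $\liminf_{R\to\infty}-\log\psi_\omega(R)/R>0$, some real-analytic time change of $\omega$ has countable Lebesgue spectrum. Otherwise every real-analytic time change of $\omega$ is rigid.
\end{enumerate}
\end{theorem}

Neither condition can hold for $d=2$. For $d\ge3$ such vectors exist by a construction of Khintchine \cite{Kh}.

\subsection{Statistical behavior of conservative flows. The global picture}

In all these flows, shear between nearby orbits competes with Denjoy--Koksma cancellations in the ergodic sums of the return time. There are three situations.

\medskip
$(i)$ \emph{Surfaces with a degenerate saddle.} Shear wins and the flow mixes \cite{Koc}. For a sufficiently strong singularity on the torus, the spectrum is typically countable Lebesgue \cite{FFK}.

$(ii)$ \emph{Surfaces with non-degenerate saddles.} Asymmetric flows typically mix \cite{KS,Ul1,Ra}. Symmetric flows typically do not \cite{Ul2}, and typical minimal ones have singular spectrum \cite{FKU}. Both rules about mixing have exceptions, found in \cite{FKZ} and \cite{CW} respectively.

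$(iii)$ \emph{Tori without fixed points.} Shear can only come from small denominators.

\medskip
Our results concern $(iii)$ and make no new claim about Arnold flows. Theorem \ref{thm2} says that the cancellations can be defeated exactly when $\omega$ has a strong resonance at \emph{every} scale. Theorem \ref{thm1} shows that shear can produce Lebesgue spectrum without the infinite multiplicity that accompanies it in \cite{FFK}.

\subsection{The construction}

As in \cite{FKZ}, the flow is a limit of non-minimal flows. Ours are periodic and are conjugate to linear flows, following Anosov and Katok \cite{AK}. Two resonances are used alternately, as in \cite{Yo,Fa1}.

We follow one vector-valued observable whose components span $L^2$. Its Fourier transform along a closed orbit depends on the frequency $\lambda$ and on two transverse coordinates. Averaging over these coordinates gives a Gram operator $\Gamma(\lambda)$. The limit has absolutely continuous spectrum if $\tr\Gamma$ converges in $L^1$, and we obtain simplicity by driving $\Gamma$ towards rank one.

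We alternate two operations. The first makes the period enormous while hardly changing $\Gamma$. It allows the following perturbations to be small in the analytic topology. The second shifts successive turns of an orbit in time, so that different values of one transverse coordinate contribute to almost disjoint sets of frequencies. These sets must fit together so well that $\tr\Gamma$ hardly changes. Proposition C achieves this through many weak modulations, adjusted so that their effect on the trace cancels to first order.

The time shifts are a variant of Ornstein's random spacers \cite{Or}, and their effect is an averaged Riesz product (compare \cite{Bo}). We estimate it with Hellinger integrals, as in Kakutani \cite{Kak}. We know \cite{OAI} only through its abstract and have not compared methods with it. The use of shear and integration by parts to bound spectral densities in Theorem \ref{thm2} has precedents in \cite{FU,FFK}. The rigidity half of that theorem is a standard Fourier argument.

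The vector $\omega$ in Theorem \ref{thm1} is built together with $F$. This leaves open the following.

\begin{question}
Does every $\omega$ satisfying the condition in Theorem \ref{thm2}(ii) have an analytic time change with simple Lebesgue spectrum?
\end{question}

\section{Periodic time changes}

Write $e(t)=e^{2\pi it}$. Let $\mathcal E$ be the Fr\'echet space of real functions on $\T^3$ that extend to entire functions. Let $\cP$ be the set of pairs $(\omega,F)\in\R^3\times\mathcal E$ with $\int F=1$ and $1/2<F<2$. Each pair defines the flow of $\omega/F$, which preserves $\mu=F\,dx$. Theorem \ref{thm1} follows from:

\begin{thmA}
Every neighborhood in $\cP$ of a pair $(\omega_0,1)$ contains a pair $(\omega,F)$, with $\omega$ rationally independent, whose flow has simple Lebesgue spectrum.
\end{thmA}

An \emph{observable} is a smooth map $f$ from $\T^3$ to a real separable Hilbert space, which we complexify when needed. Its spectral measure is defined by
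$$\int\langle f\circ\phi_t,f\rangle\,d\mu=\int e(\lambda t)\,d\sigma_f(\lambda).$$
Until Section \ref{sec:arith}, the letter $\Lambda$ denotes a compact interval in $(0,\infty)$.

\subsection{Words and Gram operators}

A \emph{frame} is a coordinate system $(x_0,x_1,x_2)$ on $\T^3$ given by a matrix in $GL_3(\Z)$. Its coordinate vector fields are $\partial_0,\partial_1,\partial_2$.

\begin{definition}
A \emph{periodic system} $\cS$ consists of a frame, a number $h\ge1$ and a real trigonometric polynomial $u$ with $\|u\|_\infty<h/4$, such that
$$\omega=h^{-1}\partial_0,\qquad F=1+h^{-1}\partial_0u$$
form a pair in $\cP$.
\end{definition}

The function $t(x)=hx_0+u(x)$ on $\R\times\T^2$ increases at unit speed along the flow, and $(y,z)=(x_1,x_2)$ is constant. So every orbit has period $h$. Define $\tilde f$ by $\tilde f(t(x),x_1,x_2)=f(x)$.

The \emph{word} $w(t;y,z)$ equals $\tilde f(t,y,z)$ in the \emph{window} $0\le t-u(0,y,z)<h$ and vanishes elsewhere. Put
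$$Wf(\lambda;y,z)=h^{-1/2}\int w(t;y,z)e(-\lambda t)\,dt .$$
By Plancherel's theorem, the norm of $Wf$ in $L^2(\R\times\T^2)$ is $\|f\|_{L^2(\mu)}$.

For a vector-valued $A\in L^2(\R\times\T^2)$ put
$$\Gamma_A(\lambda,z)=\int_\T A(\lambda;y,z)\otimes A(\lambda;y,z)\,dy,$$
where $a\otimes b$ is the operator $\langle\,\cdot\,,b\rangle a$. With $\|\cdot\|_1$ denoting the trace norm,
\begin{equation}\label{gram}
\iint\|\Gamma_A-\Gamma_{A'}\|_1\,d\lambda\,dz\le(\|A\|+\|A'\|)\,\|A-A'\|.
\end{equation}
To $(\cS,f)$ we associate
$$\Gamma(\lambda,z)=\Gamma_{Wf}(\lambda,z),\qquad \Gamma(\lambda)=\int\Gamma(\lambda,z)\,dz,\qquad \rho(\lambda)=\tr\Gamma(\lambda).$$
These are continuous functions.

\begin{lemma}\label{weak}
Consider periodic systems whose periods tend to infinity and whose pairs converge in $\cP$. For a fixed continuous $f$, the measures $\rho\,d\lambda$ converge weakly to the spectral measure of $f$ for the limit flow.
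\end{lemma}

\begin{proof}
The integral $\int e(\lambda t)\rho\,d\lambda$ is the average normalized autocorrelation of the words at lag $t$. It differs from $\int\langle f\circ\phi_t,f\rangle\,d\mu$ by at most $|t|\,\|f\|_\infty^2/h$.
\end{proof}

For a positive trace class operator $G$, let $\iota(G)=\tr G-\|G\|$. This is the sum of all eigenvalues but the largest. It is also the minimum of $\tr((1-P)G)$ over rank one orthogonal projections $P$, and it vanishes exactly when $G$ has rank at most one. We have
\begin{equation}\label{iota}
|\iota(G)-\iota(G')|\le2\|G-G'\|_1,\qquad
\iota\Big(\sum_iG_i\Big)\le\iota(G_k)+\sum_{i\ne k}\tr G_i .
\end{equation}
If $G$ acts on a direct sum and has diagonal blocks $G_1,G_2$, the min-max principle gives
\begin{equation}\label{block}
\iota(G_1)\le\iota(G)\le\iota(G_1)+\tr G_2 .
\end{equation}
We measure the failure of simplicity by
$$\cI(\Lambda)=\int_\Lambda\iota(\Gamma(\lambda))\,d\lambda,\qquad
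\cJ(\Lambda)=\int_\Lambda\int_\T\iota(\Gamma(\lambda,z))\,dz\,d\lambda .$$

\subsection{Stacking}

Let $K\ge1$ be an integer and let $\Psi(x_0,x_1)$ be a real trigonometric polynomial. The \emph{stacking} of $\cS$ by $(K,\Psi)$ is given by
$$(x_0',x_1',x_2')=(x_1,\ x_0-Kx_1,\ x_2),\qquad h'=Kh,\qquad u'=u+\Psi .$$
Its pair is
\begin{equation}\label{pair}
\omega'=\omega+\frac{\partial_1}{Kh},\qquad
F'=F+\frac{\partial_1u}{Kh}+\frac1h\Big(\partial_0+\frac{\partial_1}K\Big)\Psi .
\end{equation}
The coordinate $z=x_2$ and the vector field $\partial_2$ do not change.

Given real trigonometric polynomials $\Phi,b$ of one variable, let $\cS_K$ be the stacking of $\cS$ by $K$ and
\begin{equation}\label{psiK}
\Psi_K=K\Phi(x_1)-\Phi'(x_1)b(x_0).
\end{equation}
As $K\to\infty$, its pair converges to the \emph{limit pair} $(\omega,F^\dagger)$, where
\begin{equation}\label{dagger}
F^\dagger=F+h^{-1}\Phi'(x_1)(1-b'(x_0)).
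\end{equation}

\begin{definition}
We say that $(\cS,f)$ is \emph{$\eps$-prepared on $\Lambda$} if it comes with $\Phi,b$ such that $\|\Phi\|_\infty<h/4$, the limit pair lies in $\cP$, and, for all large $K$,
$$\int_\Lambda\int_\T\|\Gamma_{\cS_K}(\lambda,z)-\Gamma_{\cS}(\lambda,z)\|_1\,dz\,d\lambda<\eps .$$
\end{definition}

The first two conditions ensure that $\cS_K$ is a periodic system for large $K$.

\section{Proof of Theorem A}

The theorem is obtained by iterating the next proposition, which is proved in Sections \ref{sec:stack}--\ref{sec:C}. Primed quantities refer to $(\cS',f')$.

\begin{propB}
Let $(\cS,f)$ be $\eps$-prepared on $\Lambda$, and let $\cU\subset\cP$ be a neighborhood of its limit pair. Fix $\alpha,\eps'>0$, $R>\max\Lambda$, intervals $\Lambda^\circ\subset\Lambda$ and $\Lambda'$, and a finite set $Z\subset\Z^3\setminus\{0\}$.

There are a periodic system $\cS'$ with $h'\ge2h$ and an observable $f'=f\oplus f^*$, with $\|f^*\|_\infty^2\le CR\alpha$ for an absolute constant $C$, such that:
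\begin{enumerate}
\item[B1.] $(\cS',f')$ is $\eps'$-prepared on $\Lambda'$, its pair and its limit pair lie in $\cU$, and $k\cdot\omega'\ne0$ for $k\in Z$;
\item[B2.] $\int_\Lambda|\rho'-\rho-\alpha|\,d\lambda\le4\eps$;
\item[B3.] $\cJ'(\Lambda)\le2\eps$;
\item[B4.] $\cI'(\Lambda^\circ)\le\cJ(\Lambda^\circ)+4\eps+\alpha|\Lambda|$.
\end{enumerate}
\end{propB}

\begin{proof}[Proof of Theorem A]
For $n\ge2$ put $\Lambda_n=[1/n,n]$, $\alpha_n=2^{-n}$ and $\eps_n=4^{-n}$. Let $f_2:\T^3\to\ell^2$ have as components rapidly decreasing nonzero multiples of all the functions $\cos2\pi k\cdot x$ and $\sin 2\pi k\cdot x$, with $\|f_2\|_\infty\le1/10$.

Choose $\cS_2$ with $u=0$ and with its pair in the given neighborhood. With $\Phi=b=0$, it is $\eps_2$-prepared on $\Lambda_2$, simply because $2\|f_2\|_\infty^2<\eps_2$.

Given $(\cS_n,f_n)$, obtain $(\cS_{n+1},f_{n+1})$ from Proposition B with
$$\alpha=\alpha_n,\quad R=n+1,\quad\eps'=\eps_{n+1},\quad\Lambda^\circ=\Lambda_{n-1},\quad\Lambda'=\Lambda_{n+1},\quad Z=\{0<|k|\le n\},$$
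and with a neighborhood $\cU_n$ specified below. By B3 and B4, whatever these neighborhoods are,
$$\kappa_n:=\cI_n(\Lambda_{n-2})=O(n2^{-n}).$$

\smallskip\noindent\emph{Choice of $\cU_n$.}
Let $n\ge5$. Since $\Gamma_n$ is continuous, there are finitely many rank one projections $P_j$ and continuous functions $\beta_j\ge0$ supported in $\Lambda_{n-2}$ with the following properties: $\sum\beta_j\le1$, equality holds on $\Lambda_{n-3}$, and
$$\sum_j\int\beta_j\tr((1-P_j)\Gamma_n)\,d\lambda\le\kappa_n+\eps_n .$$
The function
$$D_n(\omega,F)=\sum_j\int\beta_j\,d\sigma_{(1-P_j)f_n}$$
is continuous on $\cP$. Apply Lemma \ref{weak} to $(\cS_n)_K$ as $K\to\infty$. Since $(\cS_n,f_n)$ is prepared, this gives $D_n(\omega_n,F_n^\dagger)\le\kappa_n+2\eps_n$.

Take for $\cU_n$ an open neighborhood of $(\omega_n,F_n^\dagger)$ of diameter less than $2^{-n}$, with closure in $\cU_{n-1}$ (in the given neighborhood if $n=2$). For $n\ge5$ we also require that, on $\cU_n$,
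$$D_n<\kappa_n+3\eps_n\qquad\text{and}\qquad k\cdot\omega\ne0\ \text{ for }0<|k|<n.$$
The pairs $(\omega_n,F_n)$ converge to a pair $(\omega,F)\in\bigcap\cU_n$, and $\omega$ is rationally independent. From now on spectral measures refer to this limit flow. It is ergodic, so frequency $0$ carries only the constants. By complex conjugation it is enough to consider $\lambda>0$.

\smallskip\noindent\emph{The spectral type.}
By B2,
$$\rho_{n+1}=\rho_n+\alpha_n+r_n,\qquad\int_{\Lambda_n}|r_n|\le4\eps_n .$$
Hence $\rho_n$ converges in $L^1_{\rm loc}(0,\infty)$ to a function $\rho$. On $\Lambda_n$ we have $\rho\ge\alpha_n-\sum_{j\ge n}|r_j|$, so
$$|\{\rho=0\}\cap\Lambda_n|\le4\alpha_n^{-1}\sum_{j\ge n}\eps_j\longrightarrow0 .$$
Thus $\rho>0$ almost everywhere.

The observables $f_n$ converge uniformly to the direct sum $f_\infty$ of all their summands. Lemma \ref{weak} and \eqref{gram} show that $\sigma_{f_\infty}=\rho\,d\lambda$ on $(0,\infty)$. The components of $f_\infty$ span a dense subspace of $L^2(\mu)$. So the maximal spectral type on $L^2_0(\mu)$ is Lebesgue.

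\smallskip\noindent\emph{The multiplicity.}
Let $G_n(\lambda)$ be the density of the matrix of mutual spectral measures of the components of $f_n$. By \eqref{block},
$$\int_{\Lambda_{n-3}}\iota(G_2)\le\int_{\Lambda_{n-3}}\iota(G_n)\le D_n(\omega,F)\longrightarrow0 .$$
So $G_2(\lambda)$ has rank at most one almost everywhere. The components of $f_2$ span a dense subspace, so this rank is the spectral multiplicity.
\end{proof}

\section{Fourier transforms of stacked words}\label{sec:stack}

Let $\cS'$ be a periodic system obtained by stacking $\cS$ by $(K,\Psi)$, and let $W'$ be its transform. Write $v=x_0-Kx_1\in[0,1)$. The torus with coordinates $(x_0,x_1)$ is partitioned into the segments
$$\Sigma_{l,v}=\Big\{\Big(s,\frac{l+s-v}K\Big):0\le s<1\Big\},\qquad 0\le l<K,\quad 0\le v<1 .$$
Each segment is one turn of the new flow near an old closed orbit. Given measurable $y_l(v)\in\T$ and $\tau_l(v)\in\R$, define
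$$\cT A(\lambda;v,z)=K^{-1/2}\sum_{l=0}^{K-1}e\big(-\lambda(h(l-v)+\tau_l(v))\big)\,A(\lambda;y_l(v),z).$$

\begin{lemma}\label{stack}
Let $L\ge1$ and $1/K\le\gamma\le1$. Assume that:
\begin{enumerate}
\item[(i)] $|\tilde f|\le L$ and $|\partial_t\tilde f|\le L$;
\item[(ii)] $\mathrm{dist}(x_1,y_l(v))\,(\|\partial_y\tilde f\|_\infty+\|\partial_1u\|_\infty)\le\gamma$ on $\Sigma_{l,v}$;
\item[(iii)] $|\Psi-\tau_l(v)|\le\gamma$ on $\Sigma_{l,v}$, outside a subset of $\T^2$ of area at most $\gamma$;
\item[(iv)] $|\tau_{l+1}(v)-\tau_l(v)|\le h/2$.
\end{enumerate}
Then $\|W'f-\cT Wf\|\le CL\sqrt\gamma$, with $C$ absolute.
\end{lemma}

\begin{proof}
By Plancherel's theorem, the square of the left side is
$$\frac1{Kh}\iiint\Big|w'(t';v,z)-\sum_lw\big(t'-h(l-v)-\tau_l;\,y_l,z\big)\Big|^2dt'\,dv\,dz .$$
On $\Sigma_{l,v}\times\{z\}$ with $l\ge1$, the two time coordinates are related by $t'=t+h(l-v)+\Psi$. Call such a point \emph{good} if $|\Psi-\tau_l|\le\gamma$ and $t$ is more than $2\gamma$ away from the ends of its window. At a good point the $l$-th term of the sum is $\tilde f(t+\Psi-\tau_l,y_l,z)$, by (ii). It differs from $w'$ by at most $2L\gamma$.

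We have $dt'\,dv\,dz=KhF'\,dx$ and $h\ge1$. So the other points occupy measure $O(\gamma Kh)$. The windows of the $K$ terms have total length $Kh$. If we remove from the $l$-th window the good times of the $l$-th segment, the remainders also have total measure $O(\gamma Kh)$. By (iv), each $t'$ lies in a bounded number of windows. The expression is therefore $O(L^2\gamma)$.
\end{proof}

For the stacking \eqref{psiK} we use
\begin{equation}\label{special}
y_l(v)=\frac{l+\frac12-v}K,\qquad \tau_l(v)=K\Phi(y_l(v)).
\end{equation}
Then $|\tau_{l+1}-\tau_l|\le\|\Phi'\|_\infty$. By Taylor's formula, on $\Sigma_{l,v}$,
\begin{equation}\label{taylor}
\Psi_K-\tau_l=\Phi'(y_l)\big(s-\tfrac12-b(s)\big)+O_{\Phi,b}(1/K).
\end{equation}
The points $y_l(v)$ cover $\T$ once, with $|dy|=dv/K$. So, if $\|\Phi'\|_\infty\le h/2$, bounded overlap gives
\begin{equation}\label{bounded}
\|\cT A\|\le C\|A\|
\end{equation}
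whenever $A$ is the Fourier transform in $t$ of a function supported in $|t|\le2h$.

\begin{lemma}\label{flat}
Fix real functions $\chi_1,\dots,\chi_p\in C_c^\infty((0,1))$, an interval $\Lambda$ and $\eta>0$. There is a trigonometric polynomial $\Phi$ with the following property. For all large $K$, all $h,c\in\R$, all $\lambda\in\Lambda$ and all vectors $c_1,\dots,c_p$, the function $A(y)=e(cy)\sum_k\chi_k(y)c_k$ satisfies, with the choice \eqref{special},
$$\Big\|\int\cT A\otimes\cT A\,dv-\int A\otimes A\,dy\Big\|_1\le\eta\sum_k|c_k|^2 .$$
\end{lemma}

\begin{proof}
Take a trigonometric polynomial $\Phi_0$ with $\Phi_0''\ge1$ on a compact subinterval of $(0,1)$ containing all the supports. Put $\Phi=M\Phi_0$. Extend the $\chi_k$ by zero to $\R$, and group the terms of $\int\cT A\otimes\cT A\,dv$ by the difference $j$ of the two indices. We get
$$\sum_{j\in\Z}e\Big(\frac{cj}K-\lambda hj\Big)\sum_{k,k'}c_k\otimes c_{k'}\int\chi_k\Big(y+\frac jK\Big)\chi_{k'}(y)\,e(-\lambda\varphi_j(y))\,dy,$$
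where $\varphi_j(y)=K(\Phi(y+j/K)-\Phi(y))$. The term $j=0$ is $\int A\otimes A\,dy$.

For $j\ne0$ we have $|\varphi_j'|\ge|j|M$ on the support of the integrand, and the next two derivatives of $\varphi_j$ are $O(|j|M)$. Two integrations by parts bound the integral by $C(jM)^{-2}$, where $C$ depends only on $\Phi_0$, $\Lambda$ and the $\chi_k$. Take $M$ large.
\end{proof}

\section{Construction of the next system. Proof of Proposition B}

A \emph{pattern} of length $N$ is a random vector $(\tau_0,\dots,\tau_{N-1})\in\R^N$. Its \emph{multiplier} is
$$m(\theta,\lambda)=\frac1N\,\E\Big|\sum_le(l\theta+\lambda\tau_l)\Big|^2 .$$
It is continuous and nonnegative, and $\int_\T m\,d\theta=1$ for each $\lambda$.

\begin{propC}
Let $p_0,\dots,p_{r-1}$ be positive continuous functions on $\Lambda$ and let $\eta>0$. There are patterns of a common length whose multipliers $m_0,\dots,m_{r-1}$ satisfy
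$$\iint_{\T\times\Lambda}\Big|\sum_ip_im_i-\sum_ip_i\Big|<\eta,\qquad
\iint_{\T\times\Lambda}\Big(\sum_ip_im_i-\max_ip_im_i\Big)<\eta .$$
\end{propC}

Here and in the next section, $\nu_0$ is a probability density on $\R$ such that, for some $c>0$,
\begin{equation}\label{nu}
\int e(\lambda\tau)\nu_0(\tau)\,d\tau=0\quad(\lambda\in\Lambda),\qquad \nu_0(\tau)\ge\frac{c}{1+\tau^2}.
\end{equation}
The convolution of a wide Fej\'er kernel with a Cauchy density will do.

\begin{proof}[Proof of Proposition B]
Fix a small $\eta>0$. The constants in $O(\eta)$ depend only on the data of the proposition. We obtain $\cS'$ by stacking $\cS_K$ a second time. \emph{The integer $K$ is chosen last}, and no other parameter depends on it.

\smallskip\noindent\emph{Step 1: the first stacking and the summand $f^*$.}
Let $\cB=\cS_K$ and $H=Kh$. The frame of $\cB$ is $(x_1,v,z)$, with $v=x_0-Kx_1$ and $z=x_2$. Fix $\chi\in C_c^\infty((1/4,3/4))$ with $\int\chi^2=1$. Define $f^*$, with values in $L^2([-R,R];\R^2)$, as the $H$-periodic function of the time coordinate of $\cB$ given by
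$$\tilde f^*(t)(\xi)=\sqrt\alpha\,\chi(t/H)\,(\cos2\pi\xi t,\ \sin2\pi\xi t),\qquad 0\le t<H .$$
Then $\|f^*\|_\infty^2\le CR\alpha$. Also, uniformly for $\lambda\in\Lambda$ as $K\to\infty$,
\begin{equation}\label{star}
|W_\cB f^*(\lambda;v,z)|^2=\alpha\int_{-R}^RH\,|\hat\chi(H(\lambda-\xi))|^2d\xi\longrightarrow\alpha .
\end{equation}

Put $f'=f\oplus f^*$. In the system $\cB$, the functions $\tilde f'$, $\partial_t\tilde f'$, $\partial_z\tilde f'$ and $\partial_zu_\cB$ are bounded by some $L\ge1$ independent of $K$. Indeed, $\partial_zu_\cB=\partial_2u$ and $\partial_z\tilde f^*=0$, while
$$\partial_t\tilde f=\omega_\cB\cdot\nabla f/F_\cB,\qquad \partial_z\tilde f=\partial_2f-\partial_2u\,\partial_t\tilde f .$$
It follows that $z\mapsto W_\cB f'(\cdot\,;v,z)\in L^2(d\lambda)$ has a modulus of continuity independent of $K$ and $v$.

Choose $\gamma>0$ with $L^2\sqrt\gamma\le\eta$, and then a large integer $r\ge4L/\gamma$. For $0\le i<r$ put
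$$a_i(\lambda,v)=r^{-1/2}W_\cB f'(\lambda;v,i/r),\qquad G_i(\lambda)=\int a_i\otimes a_i\,dv,\qquad \tilde p_i=\tr G_i .$$
These depend on $K$. The positive continuous functions
$$p_i(\lambda)=\frac\alpha r+\int_{i/r}^{(i+1)/r}\tr\Gamma_\cS(\lambda,z)\,dz$$
do not, and their sum is $\rho+\alpha$. Recall that $(\cS,f)$ is $\eps$-prepared. By \eqref{gram}--\eqref{block} and \eqref{star}, for large $r$ and all large $K$,
\begin{align}
\sum_i\int_\Lambda|\tilde p_i-p_i|&\le\eps+\eta,\label{weights}\\
\sum_i\int_{\Lambda^\circ}\iota(G_i)&\le\cJ(\Lambda^\circ)+2\eps+\alpha|\Lambda|+\eta .\label{oldJ}
\end{align}

\smallskip\noindent\emph{Step 2: the time shifts.}
Proposition C, applied to the $p_i$, gives patterns $(\tau^{(i)}_j)_{j<N_0}$ with multipliers $m_i$. Take them independent. Let $N_1$ be a large integer, to be fixed in Step 4 in terms of $L$, $r$, $\eta$, $Z$ and the $m_i$. Put $N=rN_0N_1$.

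Let $\zeta^{(i)}_{j'}$, for $0\le j'<N_1$, be further independent variables with density $\nu_0$. For $l=(iN_0+j)N_1+j'$ set
$$\tau_l=\tau_j^{(i)}+\zeta^{(i)}_{j'},\qquad y_l=i/r,$$
and define
$$P_i(\theta,\lambda)=(N_0N_1)^{-1/2}\sum_{l:\,y_l=i/r}e(-l\theta-\lambda\tau_l).$$
By \eqref{nu} and independence, $\E P_i\overline{P_k}=\delta_{ik}\,m_i(N_1\theta,\lambda)$ on $\T\times\Lambda$.

Approximate the law of $(\tau_l)$ by a finitely supported law, and realize it by step functions $\tau_l(v')$ on $[0,1)$. We can arrange that, on $\T\times\Lambda$,
\begin{equation}\label{cov}
\Big|\int_0^1P_i\overline{P_k}\,dv'-\delta_{ik}\,m_i(N_1\theta,\lambda)\Big|\le\frac\eta r .
\end{equation}
Consider the bounded function on $\T^2$ equal to $\tau_l(v')$ on the segment $\Sigma_{l,v'}$ of an $N$-fold stacking. Choose a trigonometric polynomial $\Psi$ that is within $\gamma$ of it outside a set of area $\gamma$.

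\smallskip\noindent\emph{Step 3: the second stacking.}
Exchange the last two coordinates of $\cB$, so that its frame is $(x_1,z,v)$. Let $\cS'$ be its stacking by $(N,\Psi(x_1,z))$. The period of $\cS'$ is $h'=NH$, and its frame is
$$(z,\ v',\ v),\qquad v'=x_1-Nz .$$
Both $\Psi(x_1,z)$ and $\partial_zu_\cB$ are trigonometric polynomials on $\T^3$ independent of $K$. In \eqref{pair} they contribute terms divided by $H$. Hence $(\omega',F')\to(\omega,F^\dagger)$ as $K\to\infty$, and $\cS'$ is a periodic system for large $K$.

If $k\ne0$ has coordinates $(k_0,k_1,k_2)$ in the frame of $\cS$, then
$$h\,k\cdot\omega'=k_0+\frac{k_1}K+\frac{k_2}{NK}.$$
This is nonzero for all $k\in Z$ once $N$ and $K$ are large.

Lemma \ref{stack} applies for large $K$. It gives
\begin{equation}\label{model}
\Big\|W'f'-e(\lambda Hv')\sum_iP_i(H\lambda,\lambda;v')\,a_i(\lambda,v)\Big\|\le CL\sqrt\gamma .
\end{equation}
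Write $m_i^\#(\lambda)=m_i(N_1H\lambda,\lambda)$. By \eqref{gram} and \eqref{cov},
\begin{equation}\label{newgram}
\int_\Lambda\int_\T\Big\|\Gamma'(\lambda,v)-\sum_im_i^\#\,a_i\otimes a_i\Big\|_1dv\,d\lambda=O(\eta).
\end{equation}

\smallskip\noindent\emph{Step 4: proof of B2--B4.}
The words of $\cB$ are bounded by $L$ and supported in $|t|\le2H$. Therefore
$$\sup_\lambda\|G_i\|_1+\int\|\partial_\lambda G_i\|_1\,d\lambda\le CL^2H .$$
Consider the integrals
$$X_1=\int_\Lambda\Big|\sum_i\tilde p_i(m_i^\#-1)\Big|,\quad
X_2=\int_\Lambda\Big(\sum_i\tilde p_im_i^\#-\max_i\tilde p_im_i^\#\Big),\quad
X_3=\int_{\Lambda^\circ}\sum_im_i^\#\iota(G_i).$$
In each of them we may replace $m_i^\#(\lambda)$ by $m_i(\theta,\lambda)$ and integrate over $\theta\in\T$ as well. To see this, cut the domain into intervals of length $1/(N_1H)$ and at most one shorter interval. On each full interval, freeze $G_i$ and the second argument of $m_i$. By the last bound and the uniform continuity of $m_i$, the total error is at most
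$$CrL^2\max_i\|m_i\|_\infty/N_1+o(1)\qquad(K\to\infty).$$
We fix $N_1$ so that this is less than $\eta$ for large $K$.

Now use $\int m_i\,d\theta=1$, Proposition C, \eqref{weights} and \eqref{oldJ}. They give
$$X_1\le2\eps+O(\eta),\qquad X_2\le\eps+O(\eta),\qquad X_3\le\cJ(\Lambda^\circ)+2\eps+\alpha|\Lambda|+O(\eta).$$
Taking traces in \eqref{newgram} and using \eqref{weights}, we get
$$\int_\Lambda|\rho'-\rho-\alpha|\le X_1+\eps+O(\eta).$$
Next apply \eqref{iota} to \eqref{newgram}, with $k=k(\lambda)$ an index maximizing $\tilde p_km_k^\#$. Do this once for fixed $v$, where $a_k\otimes a_k$ has rank at most one, and once after integrating over $v$. We obtain
$$\cJ'(\Lambda)\le X_2+O(\eta),\qquad \cI'(\Lambda^\circ)\le X_2+X_3+O(\eta).$$
For small $\eta$, this proves B2--B4.

\smallskip\noindent\emph{Step 5: proof of B1.}
Let $J_1,\dots,J_p$ be intervals partitioning $[0,1)$ on which all the $\tau_l$ are constant. The approximation to $W'f'$ in \eqref{model} has the form
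$$e(\lambda Hv')\sum_k\mathbf 1_{J_k}(v')\,c_k(\lambda,v).$$
For large $K$, bounded overlap gives $\|c_k\|_{L^2}\le CL$. Replace each $\mathbf 1_{J_k}$ by a smooth function $\chi_k$ with compact support in the interior of $J_k$, independent of $K$. We get a function $A$ with $\|W'f'-A\|=O(\eta)$. Both $A$ and $W'f'$ are Fourier transforms of functions supported in $|t|\le2h'$.

Lemma \ref{flat}, applied to the $\chi_k$, $\Lambda'$ and $\eta/p$, gives a trigonometric polynomial $\Phi_1$. Choose a trigonometric polynomial $b_1$ such that
$$\|\Phi_1'\|_\infty\,|s-\tfrac12-b_1(s)|\le\gamma/2\qquad\text{for }\gamma/2\le s\le1-\gamma/2 .$$
Neither these polynomials nor the coordinates $z,v'$ depend on $K$. So the term
$$h'^{-1}\Phi_1'(v')(1-b_1'(z))$$
in \eqref{dagger} tends to $0$ in $\mathcal E$ as $K\to\infty$. For large $K$, the pair and the limit pair of $\cS'$ lie in $\cU$, and $\|\Phi_1\|_\infty+\|\Phi_1'\|_\infty<h'/4$.

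The derivative of $f'$ along the flow of $\cS'$ is $O(L)$. This is because $\omega'=\omega_\cB+\partial_z/(NH)$ and $F'>1/2$.

Now fix $K$, and stack $\cS'$ as in \eqref{psiK}, using $\Phi_1,b_1$ and a large integer $K'$. Call the resulting transform $W''$. By \eqref{taylor}, Lemma \ref{stack} applies for all large $K'$. Together with \eqref{bounded}, it gives
$$\|W''f'-\cT A\|\le\|W''f'-\cT W'f'\|+C\|W'f'-A\|=O(\eta).$$
Lemma \ref{flat} gives $\int_{\Lambda'}\int\|\Gamma_{\cT A}-\Gamma_A\|_1=O(\eta)$. By \eqref{gram}, the Gram operators of $W''f'$ and $W'f'$ differ by $O(\eta)$ in $L^1(\Lambda'\times\T)$. This is less than $\eps'$ for small $\eta$.
\end{proof}

\section{Proof of Proposition C}\label{sec:C}

We first allow patterns with gaps. A \emph{partial pattern} of length $N$ is a random subset $P$ of $\{0,\dots,N-1\}\times\R$ with distinct first coordinates and non-random cardinality $n$. Its \emph{density} is $n/N$, and its multiplier is
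$$m_P(\theta,\lambda)=\frac1n\,\E\Big|\sum_{(l,\tau)\in P}e(l\theta+\lambda\tau)\Big|^2 .$$
Again $\int m_P\,d\theta=1$. If $Q$ is independent of $P$ and its first coordinates are at least $N$ apart, then the sum set satisfies
\begin{equation}\label{product}
m_{P+Q}=m_Pm_Q .
\end{equation}
All multipliers are considered on $\T\times\Lambda$.

\begin{lemma}\label{weakstep}
Let $g_0,\dots,g_{r-1}$ be real functions on $\T\times\Lambda$ that are trigonometric polynomials in $\theta$ with coefficients smooth in $\lambda$. There is $\eps_0>0$, depending only on these functions and on $\Lambda$, with the following property.

Let $0<\eps\le\eps_0$, and take any $r$ partial patterns of common length and density, with multipliers $m_i$. For arbitrarily large integers $M$, there are partial patterns of common length and density with multipliers
$$m_i\,(1+\eps g_i\cos2\pi M\theta).$$
The loss of density tends to $0$ as $M\to\infty$.
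\end{lemma}

\begin{proof}
Let $N$ be the common length. The set $Q=\{(jN,\zeta_j):0\le j<J\}$, with independent $\zeta_j$ of density $\nu_0$, has multiplier $1$. By \eqref{product}, we may therefore make $N$ arbitrarily large without changing the multipliers or the density.

Write $g_i=\sum_{|l|\le D}g_{il}(\lambda)e(l\theta)$. Extend $g_{il}$ to a smooth function with compact support in $(0,\infty)$, and then to $\R$ by $g_{il}(-\lambda)=\overline{g_{il}(\lambda)}$. Thus $g_{il}(\lambda)=\int e(\lambda\tau)\check g_{il}(\tau)\,d\tau$, where $\check g_{il}$ is a real Schwartz function with integral zero. By \eqref{nu}, for $\eps\le\eps_0$,
$$\nu_i(l,\tau)=\frac{\nu_0(\tau)}{2D+1}+\eps\,\check g_{il}(\tau)$$
is a probability density on $\{-D,\dots,D\}\times\R$. Its Fourier transform on $\T\times\Lambda$ is $\eps g_i$.

Put $M=N+D$ and $Q_i=\{(0,0),(M+l,\tau)\}$, where $(l,\tau)$ has law $\nu_i$. Then $m_{Q_i}=1+\eps g_i\cos2\pi M\theta$. Adding $Q_i$ gives length $2N+2D$ and multiplies the density by $N/(N+D)$.
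\end{proof}

The number $\eps_0$ deteriorates as the $g_i$ become more complicated. We compensate by using the same $g_i$ many times before readjusting them.

\begin{proof}[Proof of Proposition C]
Put $p=\sum p_i$ and fix a small $\delta>0$. We start from patterns of length one, with $m_i=1$, and improve them in rounds.

\smallskip\noindent\emph{One round.}
Suppose the current multipliers are positive. Put $q_i=p_im_i$, $q=\sum q_i$ and $\pi_i=q_i/q$. Choose $\bar g$, of the kind allowed in Lemma \ref{weakstep}, uniformly within $\delta$ of $\sum_i\pi_i\,i/r$. Set $g_i=i/r-\bar g$. Then
\begin{equation}\label{gi}
|g_i|\le2,\qquad\Big|\sum_i\pi_ig_i\Big|\le\delta,\qquad|g_i-g_k|\ge1/r\quad(i\ne k).
\end{equation}
Choose $J$ so large that $\eps=\sqrt{\delta/J}\le\min(\eps_0,1/4)$, and apply Lemma \ref{weakstep} $J$ times. This multiplies $q_i$ by
$$Y_i=\prod_{j=1}^J(1+\eps g_ic_j),\qquad c_j=\cos2\pi M_j\theta,$$
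and it multiplies $q$ by $Y=\sum\pi_iY_i$.

Take $M_1,M_2,\dots,M_J$ successively large. The integrals of finitely many given continuous functions of $(\theta,\lambda,c_1,\dots,c_J)$ are then as close as we wish to the integrals in which $c_j=\cos2\pi\vartheta_j$, with new independent uniform variables $\vartheta_j$. We compute with these variables, for fixed $(\theta,\lambda)$. All constants below are absolute.

We have $\E Y_i=1$ and
$$\E Y_iY_k=(1+\eps^2g_ig_k/2)^J=1+\delta g_ig_k/2+O(\delta^2).$$
By \eqref{gi},
$$\E(Y-1)^2=\frac\delta2\Big(\sum_i\pi_ig_i\Big)^2+O(\delta^2)=O(\delta^2).$$
Since $\sqrt Y\ge1+\frac12(Y-1)-\frac12(Y-1)^2$, it follows that
\begin{equation}\label{keep}
\E\sqrt Y\ge1-C\delta^2 .
\end{equation}
On the other hand, $\sqrt{ab}\le\frac12(a+b)-\frac1{16}(a-b)^2$ for $a,b\in[0,2]$. So, for $i\ne k$,
\begin{equation}\label{separate}
\E\sqrt{Y_iY_k}\le\Big(1-\frac{\eps^2}{32r^2}\Big)^J\le e^{-\delta/(32r^2)} .
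\end{equation}
Thus one round can be made to multiply $\iint\sqrt{pq}$ by at least $1-2C\delta^2$, and each $\iint\sqrt{q_iq_k}$ with $i\ne k$ by at most $e^{-\delta/(40r^2)}$. The loss of density is arbitrarily small.

\smallskip\noindent\emph{Conclusion.}
Perform $\lceil\delta^{-3/2}\rceil$ rounds, keeping the density above $1-\delta$. We always have $\iint q=\int p$. As $\delta\to0$, the first estimate gives $\iint(\sqrt q-\sqrt p)^2\to0$, and hence $\iint|q-p|\to0$. The second gives
$$\iint\big(q-\max_iq_i\big)\le\sum_{i\ne k}\iint\sqrt{q_iq_k}\longrightarrow0 .$$
Finally, fill each gap with an independent shift of density $\nu_0$. If the density was $\varrho$, this replaces $m_i$ by $\varrho m_i+1-\varrho$. Both integrals change by at most $2\delta\int p$.
\end{proof}

This completes the proof of Theorem \ref{thm1}.

\section{The arithmetic dichotomy. Proof of Theorem \ref{thm2}}\label{sec:arith}

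This section is independent of the previous ones. Put $\tau(x,s)=\int_0^sF(x+r\omega)\,dr$, so that $\phi_{\tau(x,s)}(x)=x+s\omega$.

\subsection{Rigidity}

Given $R$, put $\delta=\psi_\omega(R)/R$. By Dirichlet's theorem, there is an integer $1\le q\le C\delta^{-d}$ such that $q\omega$ is within $\delta$ of $\Z^d$. Integrating the Fourier series of $F$ gives
$$\sup_x|\tau(x,q)-q|\le\frac CR\sum_k|k|\,|\hat F(k)|+q\sum_{|k|>R}|\hat F(k)| .$$
If the condition in (i) fails, then $q\le R^{O(1)}$ along a sequence $R\to\infty$. If the condition in (ii) fails, then $q\le e^{o(R)}$ along such a sequence. The right side tends to zero for smooth $F$ in the first case and for analytic $F$ in the second. Along the sequence, $q\to\infty$ and $\phi_q\to\mathrm{id}$ uniformly.

\subsection{The time change}

Assume now that one of the two conditions holds. Take $B_1$ large. Given $B_n$, let $k_n$ be a shortest nonzero integer vector with $|k_n\cdot\omega|\le B_n^{-900}$. Choose its sign so that $\eps_n=k_n\cdot\omega>0$, and put $B_{n+1}=\eps_n^{-1/3}$.

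Then $|k_n|=B_n^{o(1)}$ in case (i), and $|k_n|=O(\log B_n)$ in case (ii). Accordingly,
$$F(x)=1+\sum_nB_n^{-1}\cos(2\pi k_n\cdot x)$$
is smooth or analytic. For large $B_1$ it is positive, and
\begin{equation}\label{growth}
B_{n+1}\ge B_n^{300},\qquad\eps_n=B_{n+1}^{-3},\qquad|k_n|\le B_n^{1/100}.
\end{equation}
The vectors $k_n,k_{n+1}$ are linearly independent, since otherwise $\eps_{n+1}\ge\eps_n/|k_n|$. We have $\tau=s+\sum\tau_n$, with
$$\tau_n(x,s)=\frac{\sin\pi s\eps_n}{\pi\eps_nB_n}\,\cos2\pi\Big(k_n\cdot x+\frac{s\eps_n}2\Big).$$

For bounded functions $G,G'$ put
$$I(\lambda,s)=\int_{\T^d}e(-\lambda\tau(x,s))\,G(x+s\omega)\overline{G'(x)}\,dx .$$
Let $\sigma$ be the mutual spectral measure of $G/F$ and $G'/F$. For $\beta\in C_c^\infty(\R)$, Fourier inversion and the substitution $t=\tau(x,s)$ give
$$\int\beta\,d\sigma=\iint\hat\beta(\tau(x,s))\,G(x+s\omega)\overline{G'(x)}\,dx\,ds=\int\!\Big(\int\beta(\lambda)I(\lambda,s)\,d\lambda\Big)ds .$$
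So if $I=O(s^{-2})$ locally uniformly in $\lambda\ne0$, then $\sigma$ has the continuous density $\int I(\lambda,s)\,ds$ on $\R\setminus\{0\}$.

To obtain this decay we cut out the critical points of all the cosines. Put $\delta_n=B_n^{-1/4}$. Let $\chi_n:\T\to[0,1]$ vanish within $\delta_n$ of $\{0,1/2\}$ and equal $1$ beyond distance $2\delta_n$, with $|\chi_n^{(j)}|\le C_j\delta_n^{-j}$. Set
$$X_n(x)=\prod_{m\ge n}\chi_m(k_m\cdot x).$$

\begin{lemma}\label{decay}
Let $G=PX_n$ and $G'=P'X_n$, where the derivatives of $P,P'$ of order $j$ are bounded by $LB_{n+1}^{j/40}$ for $0\le j\le8$. Let $\lambda$ lie in a fixed compact subset of $\R\setminus\{0\}$. Then
$$|I(\lambda,s)|\le CL^2s^{-2}\qquad\text{for }|s|\ge B_{n+1}^{1/8},$$
with $C$ independent of $n$.
\end{lemma}

\begin{proof}
Choose $m\ge n+1$ with $B_m^{1/8}\le|s|\le B_{m+1}^{1/8}$. Deleting all $\tau_j$ and $\chi_j$ with $j>m$ changes $I$ by at most
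$$CL^2\big(|s|/B_{m+1}+\delta_{m+1}\big)\le CL^2s^{-2}.$$
Let $(p,p')=(m-1,m)$ if $|s|\le B_m^2$, and $(p,p')=(m,m-1)$ otherwise. Since $|k_p\wedge k_{p'}|\ge1$, there is $v\in\R^d$ with
$$k_p\cdot v=1,\qquad k_{p'}\cdot v=0,\qquad|v|\le|k_{p'}|\le B_m^{1/100}.$$

We integrate by parts along $v$ with phase $\lambda\tau_p$. The factors of index $p'$ are constant along $v$. Consider the product of $P$, $P'$ and all the factors of index at most $m-2$, including the $e(-\lambda\tau_j)$. By \eqref{growth}, each derivative of this product along $v$ costs at most $CB_m^{1/20}$.

In both cases $|s|\eps_p\le\delta_p$. So, on the support of $\chi_p(k_p\cdot x)$,
$$|\partial_v\tau_p|\ge c\,|s|\delta_p/B_p,\qquad|\partial_v^j\tau_p|\le C_j|s|/B_p .$$
Each integration by parts therefore gains a factor
$$C\,\frac{B_p\max(B_m^{1/20},\delta_p^{-1})}{|s|\,\delta_p}\le C|s|^{-1/4}.$$
Eight integrations prove the lemma.
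\end{proof}

We have $X_n\to1$ in $L^2$. So the functions $PX_n/F$ with $P$ smooth are dense in $L^2(\mu)$. By Lemma \ref{decay} and ergodicity, the spectrum on $L^2_0(\mu)$ is absolutely continuous.

\subsection{The multiplicity}

Fix $\lambda_0\ne0$ and $r\ge1$. Let $\xi$ be a real smooth bump function supported near $1/4$, with $\xi(1/4)=1$. The image of $\xi(y)^2dy$ under $y\mapsto\cos2\pi y$ has a smooth compactly supported density $\nu$ with $\nu(0)>0$.

For large $n$, choose an integer $l$ with $|l\eps_{n-1}-\lambda_0|\le\eps_{n-1}$. Put
$$u(x)=\sum_{m<n}\frac{\sin2\pi k_m\cdot x}{2\pi\eps_mB_m},\qquad
P_j=e\big(\lambda_0u+(l+j)k_{n-1}\cdot x\big)\,\xi(k_n\cdot x)\quad(1\le j\le r).$$
By \eqref{growth}, these functions satisfy the hypothesis of Lemma \ref{decay} with $L$ independent of $n$. Let $\rho_{ij}$ be the mutual spectral densities of the functions $P_jX_n/F$, and put $S=B_{n+1}^{1/8}$.

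In the integral for $\rho_{ij}(\lambda_0)$, the range $|s|\ge S$ contributes $o(1)$. On $|s|\le S$, we may delete all the factors of index greater than $n$, at a total cost $O(S\delta_{n+1})=o(1)$. We may also replace $\tau_n$ by $sB_n^{-1}\cos2\pi k_n\cdot x$, and $\xi(k_n\cdot x+s\eps_n)$ by $\xi(k_n\cdot x)$, at a total cost $O(S^3\eps_n)=o(1)$.

The terms $\tau_m$ with $m<n$ add up to $u(x+s\omega)-u(x)$ and cancel against the phases of $P_i$ and $P_j$. The pair $(k_{n-1}\cdot x,k_n\cdot x)$ is uniformly distributed on $\T^2$. Hence
$$\rho_{ij}(\lambda_0)=\delta_{ij}\int_{-S}^Se\big(((l+j)\eps_{n-1}-\lambda_0)s\big)\,\hat\nu(\lambda_0s/B_n)\,ds+o(1).$$
Since $\eps_{n-1}B_n\to0$ and $S/B_n\to\infty$,
$$B_n^{-1}\rho_{ij}(\lambda_0)\longrightarrow\delta_{ij}\,\nu(0)/|\lambda_0| .$$
For large $n$, the continuous matrix $(\rho_{ij})$ is therefore invertible near $\lambda_0$. So the Lebesgue multiplicity is at least $r$ almost everywhere on a neighborhood of $\lambda_0$. As $\lambda_0$ and $r$ are arbitrary, the flow has countable Lebesgue spectrum. This proves Theorem \ref{thm2}. \qed

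\begin{thebibliography}{99}\small
\bibitem{AK} D. V. Anosov, A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem{Bo} J. Bourgain, \emph{On the spectral type of Ornstein's class one transformations}, Israel J. Math. 84 (1993).
\bibitem{CW} J. Chaika, A. Wright, \emph{A smooth mixing flow on a surface with nondegenerate fixed points}, J. Amer. Math. Soc. 32 (2019).
\bibitem{Fa1} B. Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{Fa2} B. Fayad, \emph{Rank one and mixing differentiable flows}, Invent. Math. 160 (2005).
\bibitem{Fa3} B. Fayad, \emph{Smooth mixing flows with purely singular spectra}, Duke Math. J. 132 (2006).
\bibitem{FFK} B. Fayad, G. Forni, A. Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021).
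\bibitem{FKZ} B. Fayad, A. Kanigowski, R. Zelada, \emph{A non-mixing Arnold flow on a surface}, arXiv:2308.01247.
\bibitem{FK} B. Fayad, R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018, arXiv:1809.10375.
\bibitem{FU} G. Forni, C. Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012).
\bibitem{FKU} K. Fr\c{a}czek, A. Kanigowski, C. Ulcigrai, \emph{Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus}, arXiv:2505.13193.
\bibitem{Kak} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. 49 (1948).
\bibitem{Ka} A. B. Katok, \emph{Spectral properties of dynamical systems with an integral invariant on the torus}, Funct. Anal. Appl. 1 (1967).
\bibitem{KS} K. Khanin, Ya. Sinai, \emph{Mixing for some classes of special flows over rotations of the circle}, Funct. Anal. Appl. 26 (1992).
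\bibitem{Kh} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo 50 (1926).
\bibitem{Koc} A. V. Kochergin, \emph{Mixing in special flows over a shifting of segments and in smooth flows on surfaces}, Mat. Sb. 96 (1975).
\bibitem{Ko1} A. N. Kolmogorov, \emph{On dynamical systems with an integral invariant on the torus}, Dokl. Akad. Nauk SSSR 93 (1953).
\bibitem{Ko2} A. N. Kolmogorov, \emph{The general theory of dynamical systems and classical mechanics}, Proc. ICM 1954.
\bibitem{OAI} OpenAI, \emph{A smooth three-torus diffeomorphism with simple Lebesgue spectrum}, preprint (2026), github.com/openai/math.
\bibitem{Or} D. Ornstein, \emph{On the root problem in ergodic theory}, Proc. Sixth Berkeley Symposium, vol. II (1972).
\bibitem{Pr} A. A. Prikhod'ko, \emph{On ergodic flows with simple Lebesgue spectrum}, Sb. Math. 211 (2020).
\bibitem{Ra} D. Ravotti, \emph{Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri Poincar\'e 18 (2017).
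\bibitem{Sh} M. D. Shklover, \emph{On dynamical systems on the torus with continuous spectrum}, Izv. Vuzov Mat. (1967).
\bibitem{Ul1} C. Ulcigrai, \emph{Mixing of asymmetric logarithmic suspension flows over interval exchange transformations}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem{Ul2} C. Ulcigrai, \emph{Absence of mixing in area-preserving flows on surfaces}, Ann. of Math. 173 (2011).
\bibitem{Yo} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).
\end{thebibliography}

\end{document}
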